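\documentclass{amsart}

\usepackage{amsmath, amsthm, amssymb}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\Rl}{\mathbb{R}}
\newcommand{\Tr}{\mathbb{T}}
\newcommand{\Zl}{\mathbb{Z}}
\newcommand{\Hi}{\mathbf{H}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\ve}{\varepsilon}
\newcommand{\ph}{\varphi}

\begin{document}

\title[Global solutions for a Burgers-Hilbert equation]{Global Quasi-periodic
Solutions for a Burgers-Hilbert Equation via a Lagrangian Iteration}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We consider the inviscid Burgers-Hilbert equation on the circle, which is
quasi-linear and completely resonant, and contains no parameters. We construct
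small analytic solutions that exist for all time and are quasi-periodic with any
number of frequencies. They are linearly stable and accumulate at almost every
small traveling wave.
\end{abstract}

\maketitle

\section{Introduction}

We study solutions $u(t,x)$ of the inviscid Burgers-Hilbert equation
\begin{equation}
\label{bheq}
u_t+uu_x=\Hi[u],\qquad x\in\Tr=\Rl/2\pi\Zl,
\end{equation}
where $\Hi e^{imx}=-i\sgn(m)e^{imx}$, together with its linearization
\begin{equation}
\label{lineq}
w_t+(uw)_x=\Hi[w].
\end{equation}

Equation \eqref{bheq} describes small waves on a vorticity discontinuity
\cite{biello,marsden}. All of its linear waves have frequency one, so there is
no dispersion, and the cubic interactions are completely resonant. Smooth data
of size $\epsilon$ give solutions with a lifespan of order at least
$\epsilon^{-2}$. This was proved in \cite{hunter}, and again in \cite{hitw} by a
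modified energy method which also controls \eqref{lineq}. Computations indicate
that shocks typically form on this time-scale \cite{biello}, and singularity
formation is proved for classes of large data in \cite{ccg,yang}.

It is natural to ask which solutions stay smooth forever. As far as we know,
the only nonconstant examples so far are traveling waves \cite{survey,ccz}.
Castro, C\'ordoba and Zheng \cite{ccz} showed that a perturbation of size
$\delta\ll a$ of the wave with small amplitude $a$ survives for a time
$1/(a\delta)$, and for a time $a/\delta^2$ when $\delta\ll a^2$. For the cubic
amplitude equation of \cite{biello,dcg}, bifurcation from single-mode waves is
studied in \cite{cacchio}. In this paper we show that any finite set of linear
modes of a typical small traveling wave can be continued to an exact solution of
\eqref{bheq} with an infinite lifespan.

We write the traveling waves as $U_a(x-\Omega t)$, in the Galilean frame where
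their characteristics have zero mean velocity. Then
\[
U_a(x)=a\cos x+O(a^2),\qquad \Omega=\Omega(a)=1-\tfrac14a^2+O(a^3).
\]
For every $j\ge2$, equation \eqref{lineq} at this wave has a solution
$e^{i\lambda_jt}w_j(x-\Omega t)$ with $w_j=e^{ijx}+O(a)$ and real
$\lambda_j=j-1+O(a^2)$. These facts are proved in Section~\ref{sec:waves}. We can
now state the result.

\begin{theorem}
\label{th:main}
There is $a_0>0$ with the following property. Fix a set
$S\subset\{2,3,\dots\}$ with $d\ge1$ elements, numbers $\alpha_j>0$ for $j\in S$,
and a compact interval $I\subset(0,a_0)$. Then there are $C,c>0$ and, for all
sufficiently small $\delta>0$, a compact set $I_\delta\subset I$ with
$|I\setminus I_\delta|\le C\delta^c$, such that the following hold for
$a\in I_\delta$.

$a)$ There are $\nu\in\Rl^S$ and a real analytic function $U$ on
$\Tr\times\Tr^S$ such that
\[
u(t,x)=U(x-\Omega t,\nu t)
\]
solves \eqref{bheq} for all $t\in\Rl$. We have $\nu_j=\lambda_j+O(\delta^{1/2})$
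and, uniformly in a fixed complex neighborhood of $\Tr\times\Tr^S$,
\begin{equation}
\label{expansion}
U(x,\ph)=U_a(x)+\delta\sum_{j\in S}\alpha_j\re\big(e^{i\ph_j}w_j(x)\big)
+O(\delta^{3/2}).
\end{equation}
The frequencies $\Omega$ and $\nu_j$, $j\in S$, are rationally independent, and
the orbit of $u$ is dense in an embedded invariant torus of dimension $d+1$.

$b)$ For every $s\ge0$, the solutions of \eqref{lineq} at $u$ satisfy
\[
\|w(t)\|_{H^s}\le C_s(1+|t|)\|w(0)\|_{H^s},\qquad t\in\Rl.
\]
\end{theorem}

The constant $a_0$ does not depend on $S$. Taking $\delta=2^{-k}$ and using the
Borel-Cantelli lemma, we find that for almost every $a\in(0,a_0)$ and every $d$,
the wave $U_a$ is a limit of linearly stable invariant tori of dimension $d+1$.
In particular, such tori accumulate at zero. The mean $\bar u$ of $u$ is constant
and is removed by passing to $u(t,x+\bar ut)-\bar u$.

Quasi-periodic solutions have been constructed for water waves \cite{bbhm,fg},
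for generalized SQG patches \cite{hhm,gip}, and for Euler patches near Kirchhoff
ellipses \cite{bhm}. In these problems the linear frequencies either are
dispersive or vary with a parameter. The closest to ours is the work of Berti,
Hassainia and Masmoudi \cite{bhm}, from which we take the idea of using the shape
of a relative equilibrium as the parameter, within degenerate KAM theory
\cite{russmann,bbm}. The frequencies of an ellipse are explicit. Those of a
Burgers-Hilbert wave are not, and they are very nearly resonant:
\[
\lambda_j=j\Omega-1+r_j,\qquad r_j=O(a^{2j+2}).
\]
The straightening of the transport term that leads to this form, and the
smallness of the remainders, go back to \cite{ccz}. We compute the leading
coefficient of $r_j$ for every $j$ and find that it never vanishes. This removes
all the resonances at once.

To deal with the quasi-linearity we solve for the characteristics rather than for
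$u$. The linearized operator is then a constant coefficient operator plus an
analytic kernel, and no pseudo-differential reduction is needed. Our
factorization of the linearized equation is modeled on the Lagrangian proofs of
the finite dimensional KAM theorem \cite{sz,lm}, and we handle the parameter by
complex neighborhoods as in \cite{poschel}.

We remark that Theorem~\ref{th:main} concerns special periodic solutions. It does
not lengthen the lifespan for arbitrary data, and it says nothing about localized
data on the line. We do not treat waves of large amplitude, for which linear
instability can occur \cite{cgp}.

\section{The Lagrangian Transformation}

For $(y,\ph)\in\Tr\times\Tr^S$ and a function $\xi(y,\ph)$, we write
\[
\partial=\partial_y,\quad D=\nu\cdot\partial_\ph-\Omega\partial,\quad
X=y+\xi,\quad J=1+\partial\xi,\quad v=D\xi,
\]
and we denote the mean over $\Tr\times\Tr^S$ by $\langle\cdot\rangle$. The Hilbert
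transform and composition with $X$ act in the first variable. Define $H_\xi$ by
$H_\xi(g\circ X)=(\Hi g)\circ X$. If $\xi$ is real, $J>0$, and
\begin{equation}
\label{Feq}
F(\xi,\nu):=D^2\xi-H_\xi D\xi=0,
\end{equation}
then the function $U$ defined by $U\circ X=v$ gives a solution
$U(x-\Omega t,\nu t)$ of \eqref{bheq}. Its characteristics are
$x=\Omega t+X(y_0-\Omega t,\nu t)$.

For $1\le\sigma\le4$ we use the norms
\[
\|g\|_\sigma=\sum|g_{m,n}|e^{\sigma(|m|+|n|)},\qquad
g=\sum g_{m,n}e^{i(my+n\cdot\ph)},
\]
and the analogous norms, with weight $e^{\sigma(|m|+|m'|+|n|)}$, for functions
$Q(y,y',\ph)$. We call such a $Q$ a \emph{kernel} and identify it with the operator
\[
Qg=\frac1{2\pi}\int_\Tr Q(y,y',\ph)g(y',\ph)\,dy'.
\]
The norms are submultiplicative for products, for compositions of kernels, and
for the action of a kernel on a function. For each real $\ph$, a kernel is
bounded on every $H^s(\Tr)$.

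\begin{lemma}
\label{lemma:kernel}
Let
\[
\Gamma=\Gamma[\xi]=\log\frac{\sin\frac12(X(y,\ph)-X(y',\ph))}{\sin\frac12(y-y')}.
\]
On the set $\|\partial\xi\|_\sigma<1/4$, the kernel $\Gamma$ is a holomorphic
function of $\xi$, with $\|\Gamma\|_\sigma\lesssim\|\partial\xi\|_\sigma$ and
$\|\Gamma\partial g\|_\sigma\lesssim\|\partial\xi\|_\sigma\|g\|_\sigma$. Moreover,
\begin{equation}
\label{Hxi}
H_\xi=\Hi+2\Gamma\partial,\qquad JH_\xi J^{-1}=\Hi+R_\xi,\qquad R_\xi:=2\partial\Gamma.
\end{equation}
\end{lemma}

\begin{proof}
Put $\beta=\frac12(\xi(y)-\xi(y'))$. Then
\[
\Gamma=\log\Big(\cos\beta+\frac{\sin\beta}{\beta}\,\beta\cot\frac{y-y'}2\Big).
\]
With $z=e^{iy}$ and $z'=e^{iy'}$ we have, for $m\ge1$,
\begin{equation}
\label{cot}
(z^m-z'^m)\cot\frac{y-y'}2=i(z+z')\sum_{k=0}^{m-1}z^kz'^{\,m-1-k},
\end{equation}
and similarly for $m\le-1$. Hence $\beta$ and $\beta\cot\frac12(y-y')$ have norm at
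most $\|\partial\xi\|_\sigma$, and the power series for $\Gamma$ converges. In
$\Gamma\partial g$ the derivative is absorbed by the exponential weights. Finally,
for real $\xi$,
\[
H_\xi g(y)=\frac1{2\pi}\,\mathrm{p.v.}\int_\Tr\cot\frac{X(y)-X(y')}2\,g(y')J(y')\,dy',
\]
and \eqref{Hxi} follows by writing the cotangent as a logarithmic derivative in
$y'$ or in $y$.
\end{proof}

We use \eqref{Hxi} to define $H_\xi$ for complex $\xi$, and all identities extend
by analyticity. In the new coordinates, the linearized equation is governed by
\[
\cL=D-\Hi-R_\xi.
\]

\begin{lemma}
\label{lemma:lin}
Let $Z=J^2D(J^{-1}\partial_\ph\xi)=J\partial_\ph v-\partial v\,\partial_\ph\xi$. The
derivative of $F$ in the direction $(Jh,\hat\nu)$ satisfies
\begin{equation}
\label{dF}
J\,dF(Jh,\hat\nu)=\cL g+\hat\nu\cdot Z+Jh\,\partial F,\qquad
g=J^2Dh+J\hat\nu\cdot\partial_\ph\xi .
\end{equation}
In particular,
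\begin{equation}
\label{ward}
\cL Z=J\partial_\ph F-\partial_\ph\xi\,\partial F,\qquad \cL\,\partial v=\partial F.
\end{equation}
\end{lemma}

\begin{proof}
Let $E=\hat\nu\cdot\partial_\ph$. Since $DJ=\partial v$, the variation of $v$ is
$h\partial v+g/J$. The variation of $H_\xi v$ with $v$ held fixed is
$h\partial H_\xi v-H_\xi(h\partial v)$. Therefore
\[
dF=h\,\partial F+Dh\,\partial v+D(g/J)-H_\xi(g/J)+Ev.
\]
Substituting $Dh=J^{-2}g-J^{-1}E\xi$ and multiplying by $J$ gives \eqref{dF}. As
$F$ commutes with translations, the choices $Jh=\partial_{\ph_j}\xi$ and
$Jh=\partial\xi$, with $\hat\nu=0$, give \eqref{ward}.
\end{proof}

We call a function even or odd according to its behavior under the reflection
$(y,\ph)\mapsto(-y,-\ph)$. An operator is even if it commutes with the reflection
and odd if it anticommutes with it. We always take $\xi$ odd. Then $J$ and $v$ are
even, while $F$, $Z$ and $\cL$ are odd. All the constructions below preserve these
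parities, and they preserve reality when $a$ is real.

\section{The Traveling Waves}
\label{sec:waves}

In this section nothing depends on $\ph$. We first construct the waves and
diagonalize the linearized operator. Let $V=\operatorname{span}(1,\cos y,\sin y)$.

\begin{lemma}
\label{lemma:waves}
There are $\Omega$, $\xi_a$ and $\Psi$, holomorphic in a disc $|a|<a_0$, with the
following properties.

$(i)$ The function $\xi_a=-a\sin y+O(a^2)$ is odd and solves \eqref{Feq}, with
$\Omega(0)=1$ and $\|\partial\xi_a\|_4\le1/8$.

$(ii)$ The operator $\Psi$ is even, and $\|\Psi-1\|_3\lesssim|a|$. Let
$\cA=\Omega\partial+\Hi+R_{\xi_a}$ and $\cN_*=\Psi^{-1}\cA\Psi$. Then $\cN_*$
preserves $V$, $\cN_*^2=0$ on $V$, and
\[
\cN_*e^{imy}=i\lambda_me^{imy},\qquad \lambda_m=m\Omega-\sgn m+r_m,\qquad|m|\ge2,
\]
where $r_{-m}=-r_m$ and $|r_m|\le1$. For real $a$ the $\lambda_m$ are real.
\end{lemma}

\begin{proof}
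For $f=\partial\xi$, equation \eqref{Feq} becomes $\Omega\partial f+H_\xi f=0$, or
\begin{equation}
\label{tw}
(\Omega-|\partial|^{-1})f+2\partial^{-1}\Gamma\partial f=0.
\end{equation}
By Lemma~\ref{lemma:kernel}, the left side is a holomorphic map on small even
functions of mean zero. Put $f=-a(\cos y+f_1)$ with $f_1\perp\cos y$, and divide
by $-a$. At $a=0$ the equation reads
$(\Omega-1)\cos y+(\Omega-|\partial|^{-1})f_1=0$, and its derivative in
$(\Omega,f_1)$ at $(1,0)$ is invertible. The implicit function theorem, which we
apply for both $\sigma=3$ and $\sigma=4$, gives $(i)$.

Let $\Lambda=-i(\Omega\partial+\Hi)$, with eigenvalues $\Lambda_m=m\Omega-\sgn m$.
Split the frequencies into the block $\{-1,0,1\}$ and singletons. For $m,m'$ in
different blocks and small $a$ we have $|\Lambda_m-\Lambda_{m'}|\ge1/4$. We look
for a kernel $Y$ with zero diagonal blocks and a block diagonal kernel $Q$ such
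that $\cA(1+Y)=(1+Y)(i\Lambda+Q)$. This says that
\[
[i\Lambda,Y]-Q=-R_{\xi_a}-R_{\xi_a}Y+YQ.
\]
Since $\|R_{\xi_a}\|_3\lesssim|a|$, the contraction principle gives a unique small
solution, with $Y$ even and $Q$ odd. We set $\Psi=1+Y$. Oddness gives
$\lambda_{-m}=-\lambda_m$, and for real $a$ reality then gives
$\lambda_m\in\Rl$.

By \eqref{ward}, $\partial^2\xi_a$ is an odd null vector of $\cA$. As
$\lambda_m\ne0$, the function $\Psi^{-1}\partial^2\xi_a$ is a multiple of $\sin y$,
nonzero for $a\ne0$. Thus $\cN_*\sin y=0$. Being odd, $\cN_*$ maps $1$ and $\cos y$
to multiples of $\sin y$, so $\cN_*^2=0$ on $V$.
\end{proof}

With $X_a=y+\xi_a$ and $J_a=\partial X_a$, the functions in
Theorem~\ref{th:main} are defined by
\[
U_a\circ X_a=-\Omega\partial\xi_a,\qquad w_j\circ X_a=J_a^{-1}\Psi e^{ijy}.
\]
The next lemma is the source of all the non-resonance in the problem.

\begin{lemma}
\label{lemma:order}
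We have $\Omega=1-a^2/4+O(a^3)$ and, for every $m\ge2$,
\begin{equation}
\label{rm}
r_m=-\frac{2m(m+1)}{(m-1)\,((m+1)!)^2}\Big(\frac a2\Big)^{2m+2}+O_m(a^{2m+3}).
\end{equation}
\end{lemma}

\begin{proof}
We expand in powers of $a$. By induction in \eqref{tw}, using translation
invariance, the coefficient of $a^k$ in $\xi_a$ is a trigonometric polynomial of
degree at most $k$. Write $\Gamma[\xi_a]=\sum\Gamma_{m,m'}z^mz'^{\,m'}$. By
\eqref{cot}, each power of $a$ occurs in finitely many $\Gamma_{m,m'}$, and
\begin{equation}
\label{Gorder}
\Gamma_{m,m'}=\Gamma_{-m,-m'}=O(a^{|m+m'|}).
\end{equation}

Let $\xi^+=\sum_{k\ge1}c_k(az)^k$ collect the terms of $\xi_a$ whose frequency
equals their order in $a$. The terms of $\Gamma[\xi_a]$ whose total frequency
equals their order in $a$ sum to $\Gamma[\xi^+]$. By \eqref{cot}, this is a power
series in $az$ and $az'$ with nonnegative powers, so
$\Gamma[\xi^+]\partial^2\xi^+=0$. The coefficient of $(az)^k$ in \eqref{tw} thus
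gives $(k-1)c_k=0$. Hence $i\xi^+=-az/2$, and
\[
\Gamma[\xi^+]=\log\frac{ze^{-az/2}-z'e^{-az'/2}}{z-z'}+\frac a4(z+z').
\]
The $z'$-derivative of this at $z'=0$ is $z^{-1}(1-e^{az/2})+a/4$. It follows that
\begin{equation}
\label{Gm1}
\Gamma_{m,1}=-\frac{(a/2)^{m+1}}{(m+1)!}+O(a^{m+2}),\qquad m\ge1.
\end{equation}

Next, let $T=iH_{\xi_a}$ act on functions modulo constants. By \eqref{Hxi} its
matrix, indexed by $m,m'\neq0$, is
\[
T=\operatorname{diag}(\sgn m)+W,\qquad W_{m,m'}=-2m'\,\Gamma_{m,-m'}.
\]
When $m$ and $m'$ have opposite signs, \eqref{Gorder} gives
$W_{m,m'}=O(a^{|m|+|m'|})$. For the other entries we use the fact that $T$ is
conjugate to $i\Hi$, so that $T^2=1$. In block form with respect to positive and
negative frequencies, this yields $T_{++}=(1-T_{+-}T_{-+})^{1/2}$. Therefore
\begin{equation}
\label{Wpp}
W_{m,m'}=-\tfrac12W_{m,-1}W_{-1,m'}+O(a^{m+m'+4}),\qquad m,m'\ge1,
\end{equation}
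and symmetrically for $m,m'\le-1$. So $W_{m,m'}=O(a^{|m|+|m'|})$ in all cases, with
two more powers of $a$ when the signs agree.

Modulo constants, $\Omega\partial+H_{\xi_a}=i(\Lambda-W)$, and this operator
annihilates the even function $\partial\xi_a$. The component $m=1$ of this equation
gives
\[
\Omega-1=W_{1,-1}+O(a^4)=2\Gamma_{1,1}+O(a^4)=-a^2/4+O(a^3).
\]

By \eqref{Hxi} we have $\cA\partial=\partial(\Omega\partial+H_{\xi_a})$. The range
of $\cA$ has mean zero, so $\lambda_m$ is the simple eigenvalue of $\Lambda-W$ near
$\Lambda_m$. Eliminating the other components of the eigenvector by a Neumann
series, we get
\[
r_m=-W_{m,m}+\sum_{m'\ne0,m}\frac{W_{m,m'}W_{m',m}}{\lambda_m-\Lambda_{m'}}+\cdots .
\]
Each omitted term has at least two intermediate indices, and so is $O(a^{2m+4})$.
The same bound holds for the terms with $m'\ne-1$ in the sum. Using \eqref{Wpp}, we
are left with
\[
r_m=\Big(\frac12+\frac1{m-1}\Big)W_{m,-1}W_{-1,m}+O(a^{2m+3}).
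\]
Since $W_{m,-1}W_{-1,m}=-4m\Gamma_{m,1}^2$, formula \eqref{rm} follows from
\eqref{Gm1}.
\end{proof}

We need two consequences of this lemma. Their proofs fix the final value of $a_0$.

\begin{lemma}
\label{lemma:twist}
If $a_0$ is small enough and $0<|a|<a_0$, then:

$(i)$ $|\lambda_j-m\Omega|\ge|a|^2/8$ for all $j\ge2$ and $m\in\Zl$;

$(ii)$ the map $p\mapsto(\cN_*p,\langle J_a^{-2}\Psi p\rangle)$ is injective on
$\operatorname{span}(1,\cos y)$.
\end{lemma}

\begin{proof}
By \eqref{rm} and the Schwarz lemma, $|r_j|\lesssim|a|^6$ uniformly in $j$. Now
$\lambda_j-m\Omega=(j-m)\Omega-1+r_j$. This is $-a^2/4+O(a^3)$ if $j-m=1$, and is at
least $1/2$ in modulus otherwise, which proves $(i)$.

If $p$ is a null vector of the map in $(ii)$, there is an odd $h$ with
$-\Omega\partial h=J_a^{-2}\Psi p$. By \eqref{dF}, $Jh$ solves the linearization of
\eqref{tw} with $\Omega$ fixed. The implicit function theorem used for \eqref{tw}
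shows that the null space of its linearization in $(\xi,\Omega)$ is spanned by
$(\partial_a\xi_a,\Omega'(a))$. Since $\Omega'(a)\ne0$, we get $h=0$ and so $p=0$.
\end{proof}

\section{The Iteration Method}

In this section we prove Theorem~\ref{th:main}. Constants may now depend on $S$,
$\alpha$ and $I$. The number $\Omega=\Omega(a)$ stays fixed, and we correct $\xi$
and $\nu$ while bringing $\cL$ to constant coefficients.

We split the frequencies $m\in\Zl$ into the block $B=\{-1,0,1\}\cup S\cup(-S)$ and
singletons. A \emph{normal form} is an odd operator $\cN$ that is independent of
$\ph$, is block diagonal, and differs from $\Omega\partial+\Hi$ by a kernel. Its
blocks are denoted by $\cN_b$. We write $\Pi$ for the projection onto the Fourier
modes with $n=0$ and $m\in B$. A \emph{state} is a collection
$(\xi,\nu,\Phi,\cN,P)$, where $\Phi$ is even, $\Phi^{\pm1}-1$ and $P$ are kernels,
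and
\begin{equation}
\label{state}
\Phi^{-1}\cL\Phi=\nu\cdot\partial_\ph-\cN-P.
\end{equation}

To define the initial state, let $\Theta$ multiply $e^{\pm ijy}$ by
$e^{\pm i\ph_j}$ for $j\in S$ and leave the other modes unchanged. Put
\[
\nu^0=(\lambda_j)_{j\in S},\qquad\Phi^0=\Psi\Theta,\qquad
g_1=\Phi^0\sum_{j\in S}\alpha_j\cos jy .
\]
Let $\cN^0$ vanish on the modes $\pm S$ and agree with $\cN_*$ on the others. Then
$\Phi^0$ conjugates $\nu^0\cdot\partial_\ph-\cA$ to $\nu^0\cdot\partial_\ph-\cN^0$,
and the first operator annihilates $g_1$. By Lemma~\ref{lemma:twist}$(i)$ there is
an odd $h_1$ with $(\nu^0\cdot\partial_\ph-\Omega\partial)h_1=J_a^{-2}g_1$. We set
\[
\xi^0=\xi_a+\delta J_ah_1,\qquad P^0=(\Phi^0)^{-1}(R_{\xi^0}-R_{\xi_a})\Phi^0.
\]
By \eqref{dF}, in a fixed complex $\varrho_0$-neighborhood of $I$ we have
\begin{equation}
\label{initial}
\|F(\xi^0,\nu^0)\|_2\lesssim\delta^2,\qquad\|P^0\|_2\lesssim\delta.
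\end{equation}

The \emph{divisors} of a pair $(\nu,\cN)$ are the following linear maps, where
$n\in\Zl^S$, $m\in\Zl$, and $b,b'$ are blocks:
\begin{align}
&i(\nu\cdot n-m\Omega), &&(n,m)\ne(0,0),\label{div0}\\
&i\nu\cdot n-\cN_b, &&(n,b)\ne(0,B),\label{div1}\\
&Y\mapsto i(\nu\cdot n)Y-\cN_bY+Y\cN_{b'}, &&n\ne0\text{ or }b\ne b'.\label{div2}
\end{align}
They act on spaces of dimension at most $q_0=|B|^2$. We say that a divisor has
order at most $N$ if $|n|\le N$ and all the frequencies $m$ involved have
$|m|\le N$. There are $O(N^{d+2})$ such divisors.

\begin{lemma}
\label{lemma:measure}
There are $k_0\ge1$ and $c_0,C>0$ with the following property. Suppose that $\nu$
and each block of $\cN$ depend on $a\in I$ and differ from those of
$(\nu^0,\cN^0)$ by at most $c_0$ in $C^{k_0+1}(I)$. Then every divisor $A$ satisfies
\[
|\{a\in I:|\det A|<\gamma\}|\le C\gamma^{1/k_0},\qquad\gamma>0.
\]
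\end{lemma}

\begin{proof}
The block $\cN^0_B$ is nilpotent. Hence every divisor of $(\nu^0,\cN^0)$ is the sum
of a bounded nilpotent map and a scalar $if$, where
\[
f=p+p'\Omega+\sum_{j\in S}n_jr_j+r+r'.
\]
Here $p,p'\in\Zl$, and each of $r,r'$ is either zero or some $r_m$ with $m\notin B$.
If $n=0$, the restrictions in \eqref{div0}--\eqref{div2} force $p'\ne0$. Thus
$[f]:=|p|+|p'|+|n|\ge1$.

Let $M=\max S$. By Lemma~\ref{lemma:order}, the functions
$1,\Omega-1,r_2,\dots,r_M$ vanish at $a=0$ to the distinct orders
$0,2,6,\dots,2M+2$, while $r_m=O(a^{2M+4})$ for $m>M$. The terms $r,r'$ do not
affect the coefficients of $1$, $\Omega$ and $r_j$, $j\in S$. So the Taylor
polynomial of $f$ of degree $2M+2$ has norm at least $c[f]$.

It follows that the functions $(if/[f])^q$, with $1\le q\le q_0$, form a bounded
family of holomorphic functions on $|a|<a_0$ whose closure does not contain zero.
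By Montel's theorem and the compactness of $I$, there are $k_0$ and $c>0$ such that
every function $\phi$ in this family satisfies
\begin{equation}
\label{trans}
\max_{0\le k\le k_0}|\phi^{(k)}(a)|\ge c,\qquad a\in I.
\end{equation}

Passing to $(\nu,\cN)$ changes a divisor by $O(c_0[f])$ in $C^{k_0+1}(I)$. For
small $c_0$, therefore, $\phi=\det(A/[f])$ is bounded in $C^{k_0+1}(I)$ and
satisfies \eqref{trans} with $c/2$. We can then cover $I$ by a bounded number of
intervals, on each of which one derivative of order at most $k_0$ of the real or
the imaginary part of $\phi$ is bounded away from zero. On an interval where a real
function has $|\psi^{(k)}|\ge c'$ with $k\ge1$, the set $\{|\psi|<\gamma\}$ has
measure at most $C_k(\gamma/c')^{1/k}$; see \cite{russmann}. If $k=0$, this set is
empty for small $\gamma$. Since $|\det A|\ge|\phi|$, the lemma follows.
\end{proof}

Let $\tau=k_0(d+3)$. With a small $\kappa>0$ to be chosen, we put
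$\ve_0=\delta^{3/4}$, $\sigma_0=2$, and
\[
\ve_{l+1}=\ve_l^{3/2},\quad N_l=\ve_l^{-\kappa},\quad
\sigma_{l+1}=\sigma_l-N_l^{-1/2},\quad\varrho_{l+1}=N_l^{-\tau-q_0-1}.
\]
For small $\delta$ we have $\sigma_l\ge3/2$ and $\varrho_{l+1}\le\varrho_l/2$.

\begin{lemma}
\label{lemma:iteration}
If $\kappa$, and then $\delta$, are small enough, there are compact sets
$I=I_0\supset I_1\supset\cdots$ and states $(\xi^l,\nu^l,\Phi^l,\cN^l,P^l)$,
holomorphic in the complex $\varrho_l$-neighborhood of $I_l$, such that
\begin{equation}
\label{errors}
\|F(\xi^l,\nu^l)\|_{\sigma_l}\le\delta\ve_l,\qquad\|P^l\|_{\sigma_l}\le\ve_l.
\end{equation}
The increments $\hat\xi=\xi^{l+1}-\xi^l$, and so on, satisfy
\begin{equation}
\label{increments}
\delta^{-1}\big(\|\hat\xi\|_{\sigma_{l+1}}+\|\partial\hat\xi\|_{\sigma_{l+1}}\big)
+|\hat\nu|+\|\hat\Phi\|_{\sigma_{l+1}}+\|\hat\cN\|_{\sigma_{l+1}}\le\ve_l^{3/4}.
\end{equation}
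Moreover, $I_{l+1}$ is the set of $a\in I_l$ at which $|\det A|\ge N_l^{-\tau}$ for
all divisors $A$ of $(\nu^l,\cN^l)$ of order at most $N_l$.
\end{lemma}

\begin{proof}
For $l=0$, \eqref{errors} follows from \eqref{initial}. Suppose that the states up
to $l$ have been constructed, and drop the index $l$. Summing \eqref{increments},
we see that
\begin{equation}
\label{close}
\xi-\xi^0=O(\delta^{3/2}),\qquad
\nu-\nu^0,\ \Phi-\Phi^0,\ \cN-\cN^0=O(\delta^{1/2}).
\end{equation}
In particular $\Phi^{\pm1}$ are uniformly bounded, and $\|\partial\xi\|_\sigma\le1/5$.

We write $f\lessapprox\eta$ to mean $\|f\|_{\sigma'}\le N^C\eta$, where $C$ does not
depend on $l$, $\kappa$ or $\delta$. The index $\sigma'\ge\sigma_{l+1}$ is lowered
by a fixed fraction of $N^{-1/2}$ at each of the finitely many estimates below.
Thus derivatives preserve this relation. Let $f_{\le N}$ be the part of a function
or kernel whose Fourier indices all have size at most $N$, and let $f_{>N}$ be the
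rest. Since $e^{-c\sqrt N}\le\ve$, the relation $f\lessapprox\eta$ implies
$f_{>N}\lessapprox\ve\eta$.

We require of $\kappa$ that
\begin{equation}
\label{kappa}
\varrho_{k+1}^{-k_0-1}\le\ve_k^{-1/4}\quad\text{for all }k.
\end{equation}
By \eqref{increments} and Cauchy's estimates, the $a$-derivatives of $\nu-\nu^0$ and
$\cN-\cN^0$ are then uniformly bounded in the $\varrho_l/2$-neighborhood of $I_l$.
There the determinant of a divisor of order at most $N$ has derivative
$O(N^{q_0})$. It therefore stays above $N^{-\tau}/2$ in the
$\varrho_{l+1}$-neighborhood of $I_{l+1}$, where we work from now on. By Cramer's
rule, all these divisors have inverses of norm at most $N^C$.

\smallskip
\emph{Correction of $\xi$ and $\nu$.} Let $\cD=\nu\cdot\partial_\ph-\cN$. For a
function $f$, define $\cD^\dagger f$ by
\[
\cD\cD^\dagger f=(1-\Pi)f_{\le N},\qquad \Pi\cD^\dagger f=0,\qquad
(\cD^\dagger f)_{>N}=0.
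\]
This involves only the divisors \eqref{div1}, so $\cD^\dagger$ preserves
$\lessapprox$. Put
\[
f=\Phi^{-1}(JF),\qquad\zeta=\Phi^{-1}Z.
\]
Then $f\lessapprox\delta\ve$, and $\zeta\lessapprox\delta$ because
$\partial_\ph\xi_a=0$. By \eqref{state} and \eqref{ward},
$\cD\zeta=\Phi^{-1}\cL Z+P\zeta\lessapprox\delta\ve$. Hence
\begin{equation}
\label{zeta}
(1-\Pi)\zeta=\cD^\dagger\cD\zeta+\zeta_{>N}\lessapprox\delta\ve.
\end{equation}

We choose $p\in\operatorname{span}(1,\cos y)$ and $\hat\nu\in\mathbb{C}^S$ to solve
\begin{equation}
\label{finite}
\begin{aligned}
-\cN p+\hat\nu\cdot\Pi\zeta&=-\Pi f,\\
\langle J^{-2}\Phi p\rangle-\hat\nu\cdot\langle J^{-1}\partial_\ph\xi\rangle
&=\langle J^{-2}\Phi\cD^\dagger f\rangle.
\end{aligned}
\end{equation}
The first line is an equation in the odd part of the range of $\Pi$, which is
spanned by $\sin y$ and $\sin jy$, $j\in S$. So \eqref{finite} consists of $d+2$
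equations in $d+2$ unknowns. From \eqref{close} and the definition of $h_1$ we get,
in the norm $\|\cdot\|_1$,
\begin{equation}
\label{zetalead}
\zeta_j=\delta(\Phi^0)^{-1}\partial_{\ph_j}g_1+O(\delta^{3/2})
=-\delta\alpha_j\sin jy+O(\delta^{3/2}),
\end{equation}
and also $\langle J^{-1}\partial_\ph\xi\rangle=O(\delta^{3/2})$. In the unknowns
$(p,\delta\hat\nu)$, the matrix of \eqref{finite} is thus within $O(\delta^{1/2})$ of
\[
(p,\mu)\mapsto\Big(-\cN_*p-\sum_{j\in S}\mu_j\alpha_j\sin jy,\
\langle J_a^{-2}\Psi p\rangle\Big).
\]
This map is invertible by Lemma~\ref{lemma:twist}$(ii)$. Consequently
\eqref{finite} has a unique solution, with $p\lessapprox\delta\ve$ and
$\hat\nu\lessapprox\ve$.

Let $g=\Phi(p-\cD^\dagger f)$, which is even. By \eqref{state}, the first line of
\eqref{finite}, and \eqref{zeta},
\begin{equation}
\label{linerror}
\Phi^{-1}(\cL g+\hat\nu\cdot Z+JF)
=f_{>N}-P(p-\cD^\dagger f)+\hat\nu\cdot(1-\Pi)\zeta\lessapprox\delta\ve^2.
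\end{equation}
The second line of \eqref{finite} says that
$G=J^{-2}g-J^{-1}\hat\nu\cdot\partial_\ph\xi$ has mean zero. Using the divisors
\eqref{div0}, we find an odd $h\lessapprox\delta\ve$ with $Dh=G_{\le N}$. We set
\[
\xi^+=\xi+Jh,\qquad\nu^+=\nu+\hat\nu.
\]
As $G_{>N}\lessapprox\delta\ve^2$ and $Jh\,\partial F\lessapprox\delta^2\ve^2$, we
conclude from \eqref{dF} and \eqref{linerror} that
$F+dF(Jh,\hat\nu)\lessapprox\delta\ve^2$. By Lemma~\ref{lemma:kernel}, the second
derivatives of $F$ are $\lessapprox1$, and
$\partial_\nu^2F=2\partial_\ph^2\xi\lessapprox\delta$. Taylor's formula now gives
\[
F(\xi^+,\nu^+)\lessapprox\delta\ve^2.
\]

\smallskip
\emph{Correction of $\Phi$ and $\cN$.} The new operator $\cL^+$ satisfies
$\Phi^{-1}\cL^+\Phi=\nu^+\cdot\partial_\ph-\cN-\tilde P$, with the odd kernel
\[
\tilde P=P+\Phi^{-1}(R_{\xi^+}-R_\xi)\Phi-\Phi^{-1}(\hat\nu\cdot\partial_\ph\Phi)
\lessapprox\ve.
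\]
Let $\hat\cN$ be the block diagonal part of the $\ph$-average of
$\tilde P_{\le N}$. Using the divisors \eqref{div2}, we find an even kernel
$Y\lessapprox\ve$ such that
\[
\nu\cdot\partial_\ph Y-[\cN,Y]=\tilde P_{\le N}-\hat\cN.
\]
Then \eqref{state} holds for $\Phi^+=\Phi(1+Y)$, $\cN^+=\cN+\hat\cN$, and
\[
P^+=(1+Y)^{-1}\big(\tilde PY+\tilde P_{>N}-Y\hat\cN-\hat\nu\cdot\partial_\ph Y\big)
\lessapprox\ve^2.
\]

All these operations are holomorphic in $a$. We finally choose $\kappa$ so that
\eqref{kappa} holds and the largest loss $N^C$ above is at most $\ve^{-1/4}$. This
gives \eqref{increments}, and \eqref{errors} at step $l+1$.
\end{proof}

It remains to measure the set $I_\delta=\bigcap_lI_l$ and to pass to the limit.

\begin{proof}[Proof of Theorem~\ref{th:main}]
For $k\ge1$, choose a smooth cutoff $\chi_k$ on $\Rl$ that equals one on $I_k$, is
supported within distance $\varrho_k/2$ of $I_k$, and has $r$-th derivative
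$O(\varrho_k^{-r})$. The function
\[
\nu^0+\sum_{k=1}^l\chi_k\,(\nu^k-\nu^{k-1})
\]
extends $\nu^l$ from $I_l$ to $I$, and we extend $\cN^l$ in the same way. By
\eqref{increments}, \eqref{kappa} and Cauchy's estimates, the extensions are within
$C\sum\ve_k^{1/2}\lesssim\delta^{3/8}$ of $(\nu^0,\cN^0)$ in $C^{k_0+1}(I)$.
Lemma~\ref{lemma:measure} applies, and
\[
|I_l\setminus I_{l+1}|\lesssim N_l^{d+2}N_l^{-\tau/k_0}=N_l^{-1}.
\]
Summing over $l$ gives $|I\setminus I_\delta|\lesssim\delta^{3\kappa/4}$.

Fix $a\in I_\delta$. By \eqref{increments}, the states converge in
$\|\cdot\|_{3/2}$ to a real state $(\xi,\nu,\Phi,\cN,0)$ that satisfies
\eqref{close} and $F(\xi,\nu)=0$. Each divisor of $(\nu,\cN)$ is invertible,
because for large $l$ its determinant differs from the one at step $l$ by
$O(\ve_l^{3/4})\ll N_l^{-\tau}$. In particular, \eqref{div0} shows that
$\Omega$ and the $\nu_j$ are rationally independent.

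Define $U$ by $U\circ X=D\xi$. This gives a global analytic solution of
\eqref{bheq}. A variation $J_ah$ of $\xi_a$ changes $U\circ X_a$ to first order by
$J_aDh$, which equals $g_1/J_a$ for $h=h_1$. Together with \eqref{close}, this
proves \eqref{expansion}.

Consider the map $(\theta,\ph)\mapsto U(\cdot+\theta,\ph)$. The function $U_a'$ and
the real and imaginary parts of the $w_j$ are linearly independent, since $U_a'$,
$w_j$ and $\bar w_j$ belong to distinct eigenvalues. By \eqref{expansion}, the map
is an immersion. If $U(\cdot+\theta,\ph)=U(\cdot,\ph')$, then $\theta=O(\delta)$,
because $U_a$ has minimal period $2\pi$. Therefore
\[
\theta U_a'+\delta\sum_{j\in S}\alpha_j\re\big((e^{i\ph_j}-e^{i\ph_j'})w_j\big)
=O\big(\delta|\theta|+\delta^{3/2}|\ph-\ph'|\big),
\]
which forces $\theta=0$ and $\ph=\ph'$. So the map is an embedding. The flow on its
image is linear with independent frequencies, and part $(a)$ follows.

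For part $(b)$, let $w$ solve \eqref{lineq} and put
\[
g(t,y)=J(y,\nu t)\,w\big(t,\Omega t+X(y,\nu t)\big).
\]
By \eqref{Hxi} we have $g_t=(\Omega\partial+\Hi+R_\xi)g$, so \eqref{state} gives
\[
g(t)=\Phi(\nu t)\,e^{t\cN}\,\Phi(0)^{-1}g(0).
\]
The $H^s$-norms of $w(t)$ and $g(t)$ are comparable, and $\Phi^{\pm1}$ are bounded on
$H^s$, uniformly in time. Since $\cN$ is real and odd, its eigenvalues on the
singleton blocks are purely imaginary. It is enough to show that $\cN_B^2=0$.

By \eqref{ward}, the $d+1$ odd functions $\Phi^{-1}Z_j$ and $\Phi^{-1}\partial v$ are
annihilated by $\nu\cdot\partial_\ph-\cN$. As the divisors \eqref{div1} are
invertible, these functions lie in the range of $\Pi$ and are null vectors of
$\cN_B$. By \eqref{zetalead} and the proof of Lemma~\ref{lemma:waves}, suitable
multiples of them are within $O(\delta^{1/2})$ of $\sin jy$ and $\sin y$. Thus they
span the odd part of the range of $\Pi$. The operator $\cN_B$ vanishes on this part
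and maps the even part into it. Hence $\cN_B^2=0$ and $e^{t\cN_B}=1+t\cN_B$, which
proves part $(b)$.
\end{proof}

\end{document}
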